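\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\fine}{\hfill$\Box$\medskip}

\begin{document}

\title[The Bethe--Bloch formula]{A time-dependent proof of the Bethe--Bloch formula for a fast charged particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a heavy particle of charge $Z$ which passes with velocity $v$ by an atom or a molecule with $N$ electrons. All forces are Coulomb forces, without cutoffs. The particle moves on a straight line and the electrons obey the many-body Schr\"odinger equation. We prove that, for $v\to\infty$ with $\eta=Z/v$ bounded, the energy lost by the particle, integrated over the impact parameter, is given by the Bethe--Bloch formula up to an error $O(\eta^2v^{-c})$. We determine the total inelastic cross section with the same accuracy. These two quantities govern the length and the density of a track in a cloud chamber. No expansion in the coupling $\eta$ is made.
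\end{abstract}

\maketitle

\section{Introduction}

The passage of a fast charged particle through a gas was among the first problems to which quantum mechanics was applied. A photograph taken in a cloud chamber raises two questions. The first is why a particle emitted as a spherical wave leaves a straight track. Mott \cite{m} answered it by second order perturbation theory for two atoms. Dell'Antonio, Figari and Teta \cite{dft} turned his argument into a theorem, at the same order and for a smooth short range force between the particle and the electrons. Other rigorous results concern weakly coupled oscillators \cite{rt} and repeated position measurements \cite{bbff}, \cite{bff}.

The second question is how long the track is and how many atoms are hit along it. This is how the charge and the velocity of the particle are measured. Here the Coulomb force cannot be replaced by a smooth short range one, because all distances between $1/v$ and $v$ (in atomic units) contribute. Moreover the coupling $\eta=Z/v$ need not be small. The accepted answer is that the energy lost per unit length is the number density of the atoms times
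\begin{equation}\label{BB}
S_{BB}=4\pi N\eta^2\Big[\ln\frac{2v^2}{I}-B(\eta)\Big],\qquad
B(\eta)=\sum_{n\ge1}\frac{\eta^2}{n(n^2+\eta^2)},
\end{equation}
where $I$ is the mean excitation energy of the atom. Bohr \cite{bo} found the classical limit $|\eta|\gg1$, Bethe \cite{be} found the logarithm in the first Born approximation, and Bloch \cite{bl} found the term $B(\eta)$. Later derivations of $B(\eta)$ use the phase shifts of free electrons \cite{ls} or the eikonal approximation \cite{mm}. Its origin, and the possibility of further non-perturbative terms for bound electrons, are discussed in \cite{kh}, \cite{ss}, \cite{bon}. These arguments use different approximations in different regions and do not estimate the errors.

On the mathematical side, finiteness of total cross sections is proved in \cite{es}, \cite{jkw}. High energy limits at fixed coupling are studied in \cite{wa}, \cite{it}, \cite{ew}. Boundedness of the energy and asymptotic completeness for one electron in the field of moving centers are treated in \cite{gr}, \cite{wu}. We know of no derivation of \eqref{BB} from the Schr\"odinger equation, even for hydrogen and fixed $Z$.

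In this paper we prove \eqref{BB} in the setting of Bloch, where the heavy particle follows a prescribed straight line. The target is any atom or molecule, and the estimate is uniform for bounded $\eta$. The main difficulty is that collisions of probability $O(v^{-2})$ transfer an energy of order $v^2$ and affect the result. The wave function must therefore be controlled in the energy norm, for all times. Our main tool is the conservation of the Runge--Lenz vector of an electron around the moving particle.

\section{Description of the model}

We use atomic units. The target has $N$ electrons, with positions $x=(x_1,\dots,x_N)$ and momenta $p=-i\nabla$, and fixed nuclei of charges $Z_k$ at the points $a_k$. Its Hamiltonian is
\begin{equation}
K=\frac{p^2}{2}+W,\qquad W=-\sum_{j,k}\frac{Z_k}{|x_j-a_k|}+\sum_{i<j}\frac1{|x_i-x_j|}-E_0 ,
\end{equation}
acting on antisymmetric functions of positions and spins. The constant $E_0$ is chosen so that $\inf\sigma(K)=0$. We assume that $0$ is an isolated eigenvalue of finite multiplicity. This holds for all neutral atoms and molecules and their positive ions \cite{zh}. We fix a normalized ground state $\varphi$, and we denote by $Q$ the projection onto $(\ker K)^\perp$. Ground states decay exponentially: $e^{c\la x\ra}\ker K\subset H^2$ for some $c>0$ \cite{ct}.

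The heavy particle, called the projectile, has position $R(t)=b+vte_3$, where $b\ne0$ is orthogonal to $e_3$. The electrons evolve with
\begin{equation}
H(t)=K+V(t),\qquad V(t)=\sum_jV_j(t)+\frac{NZ}{|R(t)|},\qquad V_j(t)=-\frac{Z}{|x_j-R(t)|}.
\end{equation}
The scalar term of $V$ only changes the phase of the solution, and we drop it when convenient. By \cite{y}, $H(t)$ has a unique unitary propagator $U(t,s)$. It preserves $\Sigma=\{f\in H^2:|x|^2f\in L^2\}$, and solutions with data in $\Sigma$ belong to $C(\R,\Sigma)\cap C^1(\R,L^2)$. Time derivatives of expectations are computed for such data, and the resulting bounds extend by density.

Since $\|V(s)\varphi\|\le C|Z||R(s)|^{-2}$ for large $|R(s)|$, the limit
\begin{equation}
\psi_b(t)=\lim_{s\to-\infty}U(t,s)\varphi
\end{equation}
exists. The work done by the projectile up to time $t$ is $\mathcal E_b(t)=\la\psi_b(t),H(t)\psi_b(t)\ra$. It may oscillate for large $t$, because the projectile can capture electrons. We therefore define the upper and lower stopping cross sections
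\begin{equation}
S^\pm=\int_{\R^2}\mathcal E_b^\pm\,db,\qquad \mathcal E_b^+=\limsup_{t\to\infty}\mathcal E_b(t),\qquad \mathcal E_b^-=\liminf_{t\to\infty}\mathcal E_b(t).
\end{equation}
The probability that the target leaves its ground level, and the inelastic cross section, are
\begin{equation}
\mathcal P_b=\lim_{t\to\infty}\|Q\psi_b(t)\|^2,\qquad \sigma_{\rm in}=\int_{\R^2}\mathcal P_b\,db .
\end{equation}

Our assumption on the physical parameters is that $v$ is large and
\begin{equation}\label{ass}
1\le|Z|\le\eta_0v ,
\end{equation}
where $\eta_0$ is arbitrary but fixed. Both signs of $Z$ are allowed. We put $\eta=Z/v$.

Let $D=\sum_jx_j$. The distributions of oscillator strength are the measures
\[
\mu_\alpha(d\omega)=2\omega\,\la D_\alpha\varphi,1_{d\omega}(K)D_\alpha\varphi\ra\quad(\alpha=1,2,3),\qquad \mu_\perp=\tfrac12(\mu_1+\mu_2).
\]
They are supported above the spectral gap. Since $KD_\alpha\varphi=-i\sum_jp_{j,\alpha}\varphi$, each has mass $N$ and a finite first moment. The mean excitation energy $I$ and the constant $M$ are defined by
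\begin{equation}
N\ln I=\int\ln\omega\;\mu_\perp(d\omega),\qquad M=\int\frac{\mu_\perp(d\omega)}{\omega}=\sum_{\alpha=1,2}\|QD_\alpha\varphi\|^2 .
\end{equation}

We conclude with some notation. The norm of $H^k$ is $\|\cdot\|_k$, and
\[
\tn f=\|\nabla f\|+v\|f\|,\qquad q(f)=\la f,Kf\ra .
\]
We also let the operators act on functions without antisymmetry. For these too $q(f)+C\|f\|^2$ is comparable with $\|f\|_1^2$, and $q(\varphi+f)=q(f)$. By Hardy's inequality, $W$ and $V_j/Z$ are bounded from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. Their gradients are bounded from $H^1$ to $H^{-1}$. We use the scales
\begin{equation}
b_0=v^\delta,\qquad L=b_0^{48},\qquad \tau=L/v ,
\end{equation}
where $\delta>0$ is small and will be fixed in section 7. Constants $C,c$ never depend on $v$, $Z$, $b$ or the time. Exponents in powers $L^C$ do not depend on $\delta$ either. \emph{We write $A\lesssim A'$, or $A=O(A')$, for $|A|\le C(\ln v)^CA'$.}

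\section{Result}

Our main result is the following.

\hd{Theorem 1.} {\em For every target and every $\eta_0>0$ there are $C,c,v_0>0$ such that, for $v\ge v_0$ and $Z$ as in \eqref{ass},
\begin{equation}
|S^\pm-S_{BB}|\le C\eta^2v^{-c}.
\end{equation}
The same holds if $\mathcal E_b(t)$ is replaced by the excitation energy $q(\psi_b(t))$ of the target.}

\medskip
The second theorem gives the number of atoms excited or ionized per unit length, at unit density. We write $x_j^\perp$ for the component of $x_j$ orthogonal to $e_3$.

\hd{Theorem 2.} {\em The limit
\[
A(\eta)=\lim_{r\to\infty}\Big[\frac1{4\pi\eta^2}\int_{|b|\le r}\Big\|Q\prod_j|x_j^\perp-b|^{-2i\eta}\varphi\Big\|^2db-M\ln r\Big]
\]
exists. Under the assumptions of theorem 1,
\begin{equation}
\big|\sigma_{\rm in}-4\pi\eta^2\big(M\ln v+A(\eta)+A'\big)\big|\le C\eta^2v^{-c},
\end{equation}
where, $\gamma_E$ being Euler's constant,}
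\[
A'=\int\Big(\ln\frac2\omega-\gamma_E-\frac12\Big)\frac{\mu_\perp(d\omega)}\omega+\int\frac{\mu_3(d\omega)}{2\omega}.
\]

\hd{Remark 3.1.} For fixed $Z$ we have $B(\eta)\to0$, so Bethe's formula holds for the exact dynamics. For large $|\eta|$ we have $B(\eta)=\ln|\eta|+\gamma_E+o(1)$. Hence, if $|\eta|\to\infty$ slowly enough, theorem 1 gives Bohr's logarithm $\ln(2e^{-\gamma_E}v^3/|Z|I)$. To the stated accuracy, the target enters only through $N$ and $I$, and the sign of $Z$ plays no role.

\hd{Remark 3.2.} The leading term of theorem 2 is the one predicted by the Born approximation \cite{be}, \cite{in}. The constant contains the amplitude of the Glauber approximation \cite{fr}. For Coulomb forces $\eta$ plays the role of the expansion parameter $\lambda_0/\varepsilon$ of \cite{dft}, so our results contain all orders of that expansion.

\hd{Remark 3.3.} The model is non-relativistic and has one target. We do not treat the recoil of a projectile of finite mass, nor the addition of successive collisions in a gas. The exponent $c$ given by the proof is far from optimal.

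\medskip
The proof is organized as follows. In section 4 we show that the energy of an outgoing state hardly changes up to $t=\infty$. In section 5 we describe the solution as long as the projectile has not come close to the target. This settles the collisions with $|b|>b_0$, which contribute $4\pi N\eta^2[\ln(2v/Ib_0)-\gamma_E]$.

In section 6 we compute the momentum transferred to one free electron. In section 7 we show that for $|b|\le b_0$ the electrons are essentially free during the collision, and that they leave it in an outgoing state. These collisions contribute $4\pi N\eta^2[\ln(vb_0)+\gamma_E-B(\eta)]$. The integration over $b$ that gives this value is postponed to the appendix (section 8).

\section{Estimates for large times}

An electron bouncing between the projectile and the nuclei could in principle gain an arbitrary energy. The first lemma excludes this, at the price of a factor $v$. The use of a convex function of $x/t$ follows Graf \cite{gr}; see also \cite{dg}.

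\hd{Lemma 4.1.} {\em For all $s\le t$ one has $\tn{U(t,s)f}\le C(1+v\max\{0,-s\})^C\,\tn f$.}

\hd{Proof.} We drop the scalar term of $V$. For $|t|\le C/v$ take $G=H(t)-v\sum_jp_{j,3}+C_0v^2$. If $C_0$ is large, the expectation $\la G\ra$ is comparable with $\tn{\cdot}^2$. Its time derivative is $v\la\sum_j\partial_{j,3}W\ra\le Cv\la G\ra$. So on this interval the norm grows by a bounded factor.

For $|t|\ge C/v$ let $\theta=1/(8N)$ and define on $\R^N$ the convex function
\[
m_0(y)=\max_{S\subset\{1,\dots,N\}}\Big[\sum_{j\in S}\big(y_j-\tfrac12\big)+\theta|S|^2\Big].
\]
Let $S$ be a maximizer, $i\in S$ and $j\notin S$. Comparison with $S\setminus\{i\}$ and $S\cup\{j\}$ gives
\[
y_i\ge\tfrac12-\theta(2|S|-1),\qquad y_j\le\tfrac12-\theta(2|S|+1).
\]
Thus $y_i\ge\frac14$, $y_j\le\frac12$ and $y_i-y_j\ge2\theta$. Let $m$ be the convolution of $m_0$ with a smooth probability density supported in $|y|\le\theta/2$, and let $u=\nabla m$. Then $m$ is convex, and $m-y\cdot u$ and all derivatives of $m$ are bounded. Moreover
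\begin{equation}\label{flat}
u_j=0\ \text{ if } y_j\le\tfrac18,\qquad u_j=1\ \text{ if } y_j\ge\tfrac34,\qquad u_i=u_j\ \text{ if } |y_i-y_j|<\theta .
\end{equation}
Put $y_j=x_{j,3}/(vt)$ and
\[
G=H(t)-v^2(m-y\cdot u)-\frac v2\sum_j(u_jp_{j,3}+p_{j,3}u_j)+C_0v^2 .
\]
Again $\la G\ra$ is comparable with $\tn\cdot^2$. We have
\begin{align*}
\partial_tG+i[H,G]={}&-\frac1t\sum_{i,j}(p_{i,3}-vy_i)\,\partial_i\partial_jm\,(p_{j,3}-vy_j)+\frac{\Delta^2m}{4v^2t^3}\\
&+v\sum_j\big[(u_j-1)\partial_{j,3}V_j+u_j\partial_{j,3}W\big].
\end{align*}
By \eqref{flat}, the last sum contains only forces at distances larger than $cv|t|$. So the last two terms are at most $Ct^{-2}$. For $t>0$ the first term is non-positive. For $t<0$ its expectation is at most $C|t|^{-1}\la G\ra$, because $\partial_i\partial_jm\neq0$ only for $y_i,y_j\in[0,1]$. Gronwall's inequality concludes the proof.\fine

We now describe the outgoing states. Let $\kappa_0=v/24$ and $\kappa_*=\kappa_0/400$. Fix a $\kappa_*/16$-net, with a bounded number of points, of the set
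\[
\{k\in\R^3:\ |k|\ge\kappa_0/16,\ \ v/2\le|k-ve_3|\le2v\}.
\]
A \emph{channel} is a vector $w\in\R^{3N}$ of one of two kinds. The first is $w=0$, for which we put $W_w=W$. In the second kind one component $w_j$ belongs to the net and the others vanish. We then put $\kappa_w=\kappa_*$, and $W_w$ is $W$ without the terms containing $x_j$. Define
\[
K_w=\tfrac12|p-w|^2+W_w,\qquad \Gamma_w=\gamma(K_w/\kappa_w^2),
\]
where $\gamma\in C_0^\infty(-\frac14,\frac14)$ equals $1$ on $[-\frac18,\frac18]$. The operator $\Gamma_w$ commutes with $p^2/2+W_w$.

Write $\Gamma_w$ as an integral of resolvents by the Helffer--Sj\"ostrand formula \cite{dg}. The resolvent identity and Hardy's inequality give $\|\la p/v\ra^2\Gamma_w\|\le C$ and, for a function $a(x)$,
\begin{gather}
\|\la p/v\ra[\Gamma_w,a]\|\le \frac Cv\|\nabla a\|_\infty,\qquad
\|\la p/v\ra^2[\Gamma_w,a]\|\le \frac Cv\|\nabla a\|_\infty+\frac C{v^2}\|\Delta a\|_\infty,\label{HS}\\
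\tn{\Gamma_wf-\gamma(|p-w|^2/2\kappa_w^2)f}\le Cv^{-1}\|f\|_1 .\label{HS2}
\end{gather}

In the rest of this section $vt_0\ge\max\{b_0,8|b|\}$. We call a function \emph{remote} at time $t$ if, on its support, every electron is at distance at least $vt/4$ from $R(t)$. The next lemma is a maximal velocity estimate, of the type described in \cite{dg}.

\hd{Lemma 4.2.} {\em Let $f\in L^2$ be supported in $|x-wt_0|\le2\kappa_wt_0$. There is a remote function $A(t)\in H^2$, $t\ge t_0$, such that}
\[
\tn{A(t_0)-\Gamma_wf}+\int_{t_0}^\infty\tn{(i\partial_t-H)A}\,dt\le\frac{C\|f\|}{vt_0}.
\]

\hd{Proof.} Take $\|f\|=1$, write $\kappa=\kappa_w$, $\Gamma=\Gamma_w$, and put $y=(x-wt)/(\kappa t)$. Functions supported in $|y|\le6$ are remote. On that set all distances occurring in $W-W_w$ exceed $cvt$. Let $\widetilde V$ be $V+W-W_w$ times a smooth function of $y$ which is $1$ for $|y|\le5$ and $0$ for $|y|\ge6$. Then $|\widetilde V|\le C/t$ and $|\nabla\widetilde V|\le C/(vt^2)$.

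Let $\widetilde\psi$ evolve with $\widetilde H=p^2/2+W_w+\widetilde V$ from $\widetilde\psi(t_0)=f$, and put $\xi=\Gamma\widetilde\psi$. Then
\begin{equation}\label{xi}
i\partial_t\xi=\widetilde H\xi+[\Gamma,\widetilde V]\widetilde\psi,\qquad \tn{[\Gamma,\widetilde V]\widetilde\psi}\le C/(vt^2).
\end{equation}
Let $s=(|y|-2)_+$, $\Phi(s)=s^3/(1+s)$, $\rho=\kappa t\,\Phi(s)^{1/2}$ and $\sigma=\Phi'(s)^{1/2}$. Then $|\nabla\rho|\le C$ and $|\nabla\sigma|\le C/(\kappa t)$. Since $2\Phi\le s\Phi'$,
\[
(\partial_t+w\cdot\nabla)\rho^2\le-2\kappa^2t\sigma^2,\qquad|\nabla\rho^2|=\kappa t\sigma^2 .
\]
Hence $a(t)=\|\rho\xi\|$ satisfies
\[
(a^2)'\le-2\kappa^2t\|\sigma\xi\|^2+\kappa t\|\sigma\xi\|\,\|\sigma(p-w)\xi\|+2a\|\rho[\Gamma,\widetilde V]\| .
\]
Let $\Gamma'$ be an operator of the same form as $\Gamma$, with $0\le\Gamma'\le1$ and $\Gamma'\Gamma=\Gamma$. For large $v$ we have $\|(p-w)\Gamma'\|\le\kappa$. So \eqref{HS} gives $\|\sigma(p-w)\xi\|\le\kappa\|\sigma\xi\|+C/(\kappa t)$.

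For the last term, write $\rho=\rho_1+\rho_2$, where $\rho_2=(\rho-C\kappa t)_+$ vanishes on the support of $\widetilde V$. Then $\rho[\Gamma,\widetilde V]=\rho_1[\Gamma,\widetilde V]+[\rho_2,\Gamma]\widetilde V$ has norm at most $C/(vt)$. We obtain $(a^2)'\le C(a+v^{-1})/(vt)$. Also $a(t_0)=\|[\rho,\Gamma]f\|\le C/v$. Therefore
\[
\|1_{|y|\ge3}\,\xi\|\le\frac{Ca(t)}{vt}\le C\,\frac{1+\ln(t/t_0)}{v^2t}.
\]
The same bound holds for $\|\la p/v\ra^2\zeta\xi\|$ if $\zeta\in C_0^\infty$ is a function of $y$ supported in $|y|\ge3$. This follows from $\zeta\xi=\Gamma'\zeta\xi+[\zeta,\Gamma']\xi$ and \eqref{HS}.

Take $A=\chi(y)\xi$, where $\chi=1$ for $|y|\le4$ and $\chi=0$ for $|y|\ge5$. On its support $H=\widetilde H$. Using \eqref{xi} and the last bound we get
\[
\tn{(i\partial_t-H)A}\le C\,\frac{1+\ln(t/t_0)}{vt^2}.
\]
Finally $A(t_0)-\Gamma f=[\chi,\Gamma]f$ is estimated by \eqref{HS}.\fine

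The failure of $f$ to be outgoing at time $t_0$ is measured by the norm
\[
d(f)=\inf\Big\{\tn{f-\textstyle\sum_w\Gamma_wf_w}+\dfrac1{vt_0}\sum_w\|f_w\|\Big\}.
\]
The infimum is over the functions $f_w$ supported in $|x-wt_0|\le2\kappa_wt_0$. Using only the channel $w=0$ and \eqref{HS2}, we find
\begin{equation}\label{dX}
d(f)\lesssim\|f\|_1+v\|1_{|x|>vt_0/12}f\| .
\end{equation}

\hd{Proposition 4.3.} {\em Suppose that $\psi_b(t_0)=\varphi+f$ up to a phase, and put $\bar d=d(f)+|\eta|/(vt_0)$. Then
\[
\mathcal E_b^\pm=q(f)+O\big(\bar d\,(\|f\|_1+\bar d)\big),\qquad \mathcal P_b^{1/2}=\|Qf\|+O(\bar d).
\]
The first formula also holds for the upper and lower limits of $q(\psi_b(t))$.}

\hd{Proof.} Choose a nearly optimal decomposition of $f$, and let $A$ be the sum of the corresponding functions of lemma 4.2. By lemma 4.1, $U(t,t_0)f=A(t)+e(t)$ with $\tn e\lesssim d(f)$. Put $S=(i\partial_t-H)A$. Since $A$ is remote, $|\nabla V|\le C/(vt^2)$ on its support. Thus
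\[
\Big|\frac d{dt}\|A\|\Big|\le\|S\|,\qquad\Big|\frac d{dt}q(A)\Big|\le C\|A\|_1\Big(\frac{\|A\|}{vt^2}+\|S\|_1\Big).
\]
The first inequality gives $\sup\|A\|\lesssim\sum_w\|f_w\|\lesssim vt_0\,d(f)$. It follows that, for all $t\ge t_0$,
\[
\|A\|_1\lesssim\|f\|_1+d(f),\qquad q(A)-q(f)=O\big(d(f)(\|f\|_1+d(f))\big).
\]

Next we evolve $\varphi$. Let $\chi_t$ be a smooth function of $x/(vt)$, equal to $1$ near $0$ and supported in $|x|\le vt/12$. The function $S'(s)=(H-i\partial_s)\chi_s\varphi$ satisfies $\|S'(s)\|_1\lesssim|Z|(vs)^{-2}$. Apply the preceding argument to $U(t,s)S'(s)$, with the decomposition used in \eqref{dX}, and integrate over $s\in[t_0,t]$. This gives
\[
U(t,t_0)\varphi=\chi_t\varphi+A'(t)+e'(t),\qquad\|A'\|_1+\tn{e'}\lesssim|\eta|/(vt_0),
\]
with $A'$ remote. Since $\chi_t\varphi\to\varphi$ in $H^1$, the claim for $q(\psi_b(t))$ follows.

On remote functions $|V|\le C/t$. Moreover $|\la e+e',V(e+e')\ra|\le C\tn{e+e'}^2\lesssim\bar d^{\,2}$. This proves the claim for $\mathcal E_b^\pm$. Finally $|\frac d{dt}\|Q\psi_b\||\le\|V(1-Q)\|\le C|Z|(vt)^{-2}$. So $\mathcal P_b$ exists and satisfies the stated bound.\fine

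\section{Estimate of the distant collisions}

Let $\varrho(t)=\min_{s\le t}|R(s)|$ be the least distance reached by the projectile up to time $t$. We shall often use that $v\int_{-\infty}^t|R|^{-1-j}ds\le C\varrho(t)^{-j}$ for $j>0$. The linear response in the dipole approximation is
\[
\psi_{\rm lin}(t)=i\int_{-\infty}^te^{-i(t-s)K}E(s)\cdot D\varphi\,ds,\qquad E=\frac{ZR}{|R|^3}.
\]

\hd{Proposition 5.1.} {\em Suppose that $\varrho_1=\varrho(t_1)\ge b_0$ and $vt_1\le\varrho_1^{1+\delta/16}$. Then $\psi_b(t_1)=\varphi+f+e$, where $f$ is supported in $|x|\le2\varrho_1^{1/2}$ and, for every $n$,}
\[
\|f\|_2\lesssim|\eta|\varrho_1^{-1},\qquad\|f-\psi_{\rm lin}(t_1)\|_1\lesssim|\eta|\varrho_1^{-3/2},\qquad\tn e\lesssim\varrho_1^{-n}.
\]

\hd{Proof.} We consider times $t\le t_1$. Let $\chi$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $V_c=\chi(|x|/|R|)V$. Then
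\[
|V_c|\le C|Z||x||R|^{-2},\qquad|\partial_t^j\partial_x^\alpha V_c|\le C|Z|v^j|R|^{-1-j-|\alpha|}.
\]
Let $U_c$ be the propagator of $K+V_c$, and let $\psi(t)=\lim_{s\to-\infty}U_c(t,s)\varphi$. We have $\frac d{dt}\|K\psi\|\le\|[K,V_c]\psi\|\le C|Z||R|^{-2}\|\psi\|_1$ and $\|(1-Q)\partial_t\psi\|\le C|Z||R|^{-2}$. Together with the spectral gap this gives
\begin{equation}\label{H2}
\|\psi-\varphi\|_2\lesssim|\eta|/\varrho .
\end{equation}

The main step is to prove that, for every $n$,
\begin{equation}\label{loc}
\|\psi\|_{H^2(|x|>\varrho^{1/2})}\lesssim\varrho^{-n}.
\end{equation}
We use regularity in time. Put $\lambda=\varrho/v$, a non-increasing function of $t$. Differentiate with respect to $\sigma$ the identity
\[
\psi(t+\sigma)-\psi(t)=-i\int_{-\infty}^tU_c(t,s)\big(V_c(s+\sigma)-V_c(s)\big)\psi(s+\sigma)\,ds .
\]
By induction the derivatives $\psi^{(k)}=\partial_t^k\psi$ exist, and $\|\psi^{(k)}\|\lesssim\lambda^{-k}$. They satisfy
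\begin{equation}\label{der}
K\psi^{(k)}=i\psi^{(k+1)}-\sum_{j=0}^k\binom kj(\partial_t^jV_c)\psi^{(k-j)},\qquad|\partial_t^jV_c|\lesssim\lambda^{-1-j}.
\end{equation}
Let $\zeta_0,\zeta_1,\dots$ be smooth functions of $|x|/r$ with values in $[0,1]$, equal to $0$ for $|x|\le r/2$ and to $1$ for $|x|\ge r$. We choose each of them equal to $1$ on the support of the next. We shall use
\begin{equation}\label{IMS}
q(\zeta f)=\re\la\zeta f,\zeta Kf\ra+\tfrac12\|(\nabla\zeta)f\|^2 .
\end{equation}

Suppose first that $\lambda\ge b_0^{1/8}$, and take $r=\lambda^{1/4}$. By the gap, $q(f)\ge c\|f\|^2$ for antisymmetric $f$ supported in $|x|\ge r/2$. So \eqref{IMS} gives
\[
\|\zeta_{m+1}\psi^{(k)}\|\lesssim\|\zeta_mK\psi^{(k)}\|+r^{-1}\|\zeta_m\psi^{(k)}\|.
\]
By \eqref{der} and induction on $m$, we get $\|\zeta_m\psi^{(k)}\|\lesssim\lambda^{-k-m/4}$ for all $m,k$. Here $\varrho\le\lambda^{1+8/\delta}$, so for large $m$ this is smaller than any given power of $1/\varrho$.

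The remaining times, if there are any, form an interval $(t_*,t_1]$ on which $\varrho\le v^2$. Put $\bar\lambda=\min\{1,\lambda\}$. For $t<0$ we have $|t|\le\lambda\le b_0^{1/8}$. For $t>0$, $\lambda$ is constant and $t_1\le\lambda b_0^{1/8}$. Hence $\int_{t_*}^{t_1}\bar\lambda^{-1/2}dt\lesssim b_0^{1/4}$. Take $r=b_0^{1/2}$. We claim that
\[
\|\zeta_{2m}\psi^{(k)}\|\lesssim b_0^{-m/4}\,\bar\lambda^{-k}\qquad\text{for all }m,k .
\]
This holds for $m=0$, and it holds at $t_*$ by the first case. Assume it for $m$ and all $k$. Then \eqref{der} and \eqref{IMS} give $\|\zeta_{2m+1}\psi^{(k)}\|_1\lesssim b_0^{-m/4}\bar\lambda^{-k-1/2}$. Moreover
\[
\frac d{dt}\|\zeta_{2m+2}\psi^{(k)}\|\lesssim b_0^{-1/2}\|\zeta_{2m+1}\psi^{(k)}\|_1+\sum_{j=1}^k\|\partial_t^jV_c\|_\infty\|\zeta_{2m+2}\psi^{(k-j)}\| .
\]
Since $\int_{-\infty}^t\|\partial_t^jV_c\|_\infty\lesssim\bar\lambda^{-j}$, the claim for $m+1$ follows by induction on $k$.

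In both cases $\psi$ and $K\psi$ are $O(\varrho^{-n})$ on the support of $\zeta_m$, for large $m$. By \eqref{IMS} so is $\nabla\psi$ on the support of $\zeta_{m+2}$, and then so is $K(\zeta_{m+2}\psi)$. This proves \eqref{loc}.

Now $\widetilde\psi=\chi(2|x|/|R|)\psi$ is supported where $V_c=V$. By \eqref{loc}, $\tn{(i\partial_t-H)\widetilde\psi}\lesssim v^2|R|^{-1}\varrho^{-n}$. The growth factor in lemma 4.1 is at most $\varrho(s)^C$, and $v\le\varrho^{1/\delta}$. So Duhamel's formula gives $\tn{\psi_b(t_1)-\widetilde\psi(t_1)}\lesssim\varrho_1^{-n}$ for every $n$. We take for $f$ the function $\psi(t_1)-\varphi$, smoothly cut off between $|x|=\varrho_1^{1/2}$ and $|x|=2\varrho_1^{1/2}$.

It remains to compare with $\psi_{\rm lin}$. We have
\[
(i\partial_t-K)(\psi-\varphi-\psi_{\rm lin})=V_c(\psi-\varphi)+(V_c+E\cdot D)\varphi .
\]
By \eqref{H2} and \eqref{loc}, the $H^1$ norm of the right side is $O\big(|Z|(|R|^{-2}\varrho^{-1/2}+|R|^{-1}\varrho^{-n})\big)$. Its integral up to $t_1$ is $O(|\eta|\varrho_1^{-3/2})$. Since $e^{-itK}$ is uniformly bounded on $H^1$, the proof is complete.\fine

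\hd{Proposition 5.2.} {\em Up to errors $O(\eta^2b_0^{-\delta/16})$,}
\begin{align}
\int_{|b|>b_0}\mathcal E_b^\pm\,db&=4\pi N\eta^2\Big[\ln\frac{2v}{Ib_0}-\gamma_E\Big],\label{far1}\\
\int_{|b|>b_0}\mathcal P_b\,db&=4\pi\eta^2\Big[M\ln\frac v{b_0}+A'\Big].\label{far2}
\end{align}

\hd{Proof.} We apply propositions 5.1 and 4.3 with $vt_0=vt_1=|b|^{1+\delta/16}$. An integration by parts in $s$ gives $\|K\psi_{\rm lin}\|\lesssim|Z||b|^{-2}$. Hence $\tn{(1-\Gamma_0)\psi_{\rm lin}}\lesssim|\eta||b|^{-2}$. By \eqref{HS2}, $\tn{(1-\Gamma_0)(f-\psi_{\rm lin})}\lesssim|\eta||b|^{-3/2}$. Since $|\eta|\ge1/v$, the remainder $e$ is negligible. Therefore $d(f+e)\lesssim|\eta||b|^{-3/2}$.

Put $a_b=\int_\R e^{isK}E(s)\cdot D\varphi\,ds$. Then $\|a_b\|_1\lesssim|\eta|/|b|$, and the times $s>t_1$ contribute $O(|\eta|/vt_1)$ to it. So
\[
|\mathcal E_b^\pm-q(a_b)|+\big|\mathcal P_b-\|Qa_b\|^2\big|\lesssim\eta^2|b|^{-2-\delta/16}.
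\]
In terms of the modified Bessel functions,
\[
\int_\R e^{i\omega s}E(s)\,ds=\frac{2Z\omega}{v^2}\Big(\mathsf K_1(\xi)\frac b{|b|}+i\mathsf K_0(\xi)e_3\Big),\qquad\xi=\frac{\omega|b|}v .
\]
The mixed terms vanish after integration over the direction of $b$. With $\xi_0=\omega b_0/v$ we get
\[
\int_{|b|>b_0}\!q(a_b)\,db=4\pi\eta^2\Big[\int\!\mu_\perp(d\omega)\!\int_{\xi_0}^\infty\!\xi\mathsf K_1^2\,d\xi+\int\!\mu_3(d\omega)\!\int_{\xi_0}^\infty\!\xi\mathsf K_0^2\,d\xi\Big].
\]
The same formula holds for $\|Qa_b\|^2$ with an additional factor $1/\omega$. The two inner integrals equal $\ln(2/\xi_0)-\gamma_E-\frac12$ and $\frac12$, with errors at most $C\xi_0^{1/2}$ for all $\xi_0>0$. Since $\mu_\perp$ and $\mu_3$ have mass $N$ and finite first moments, \eqref{far1} and \eqref{far2} follow.\fine

\section{One electron in the field of the projectile}

In this section $x\in\R^3$, and functions take values in a Hilbert space which accounts for the other variables. Let $u(t,s)$ be the propagator of $p^2/2+V_1(t)$. Put
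\[
z=x-R(t),\qquad \hat z=z/|z|,\qquad P=p-ve_3,\qquad T=\tfrac12p^2-vp_3 .
\]
By Galilean invariance $z$ and $P$ evolve with the Coulomb Hamiltonian
\[
h=\tfrac12P^2-Z/|z|=\tfrac12v^2+T+V_1 .
\]
Thus $h$ and $z\times P$ are conserved. Let $\Pi_l$ be the projection onto angular momentum $l$ for $z\times P$, and let $\Lambda=\sum_l(l+\frac12)^{-1}\Pi_l$.

A linear combination $Y$ of $z,\hat z,P$ splits as $Y^++Y^-$, where $Y^\pm$ changes $l$ by $\pm1$. The scalar products $(Y^\pm)^*\cdot Y^\pm$ and $(Y^+)^*\cdot Y^-$ commute with rotations. Therefore
\begin{equation}\label{orth}
\Big\|\sum_{l,\pm}c_l^\pm Y^\pm\Pi_lf\Big\|^2=\sum_{l,\pm}|c_l^\pm|^2\,\|Y^\pm\Pi_lf\|^2 .
\end{equation}
In a term $Y^\pm\Pi_l$ we denote by $n$ the larger of the two angular momenta involved. So $n=l+1$ for $Y^+$ and $n=l$ for $Y^-$.

The key fact is that the operators
\begin{equation}\label{RL}
\Big(P^\pm\mp\frac{iZ}n\,\hat z^\pm\Big)\Pi_l
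\end{equation}
are conserved. They are multiples of the components of the Runge--Lenz vector \cite{pa}. To check this directly, note that on reduced radial functions the raising operator acts as $-i\mathsf a_n\otimes\hat z^+$, where $\mathsf a_n=\partial_r-n/r+Z/n$. The radial Hamiltonians satisfy
\[
2h_{n-1}=\mathsf a_n^*\mathsf a_n-Z^2/n^2,\qquad 2h_n=\mathsf a_n\mathsf a_n^*-Z^2/n^2 .
\]
So $\mathsf a_n$ intertwines their unitary groups. The lowering operator is the adjoint.

\hd{Lemma 6.1.} {\em For all $b,s,t$ one has $\|\Lambda f\|\lesssim v^{-1}\|f\|_1$ and $\|[p,u(t,s)]f\|\lesssim|\eta|\,\|f\|_1$.}

\hd{Proof.} In momentum space $\Pi_l$ acts on the spheres $|P|={\rm const}$, after conjugation by a phase. Its norm from $L^1(S^2)$ to $L^2(S^2)$ is at most $(2l+1)^{1/2}$. Let $f_k$ be a dyadic piece of $f$, with $\la p\ra$ of order $k\le v/4$. On each sphere it is supported in a solid angle at most $C(k/v)^2$. Thus $\|\Pi_lf_k\|^2\le C(2l+1)(k/v)^2\|f_k\|^2$.

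We use this bound for $l\le v/k$ and orthogonality for larger $l$. We obtain $\|\Lambda f_k\|\lesssim(k/v)\|f_k\|$. The sum over $k$ costs a logarithm, and for momenta above $cv$ the claim is trivial.

By \eqref{RL} and \eqref{orth}, $p$ differs from a conserved operator by an operator $B$ with $\|Bf\|\le C|Z|\|\Lambda f\|$. Since $\Lambda$ is conserved, the second bound follows from the first.\fine

We call $f$ \emph{admissible} if it is supported in $|x|\le b_0$ and $\|f\|_2+v^{-1}\|f\|_3\lesssim1$. For an observable $Y$ at time $t$ we write $Y_t=u(t,-\tau)^*Yu(t,-\tau)$. The momentum transfer turns out to be
\begin{equation}\label{Xi}
\Xi=\sum_{l,\pm}\frac{\pm2i\eta}{n\mp i\eta}\,P^\pm\Pi_l ,
\end{equation}
with the projections taken at time $-\tau$.

\hd{Proposition 6.2.} {\em Let $|b|\le b_0$ and let $f$ be admissible. There is a function $\Omega\ge0$ with $\tau^{-1}\int_{-\tau}^{2\tau}\Omega^2dt\lesssim b_0^{-6}$ such that, for $t\in[\tau,2\tau]$,}
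\begin{align}
\|(p_t-p-\Xi)f\|&\lesssim|\eta|\,(\Omega(t)+b_0^{-3}),\label{ka}\\
\|\big((x-tp)_t-(x+\tau p)\big)f\|&\lesssim\tau|\eta|\,(\Omega(t)+b_0^{-3}),\label{kb}\\
\big\||z|^{-1}u(t,-\tau)f\big\|&\le\Omega(t).\label{kc}
\end{align}

\hd{Proof.} The function $\Phi(t)=\Lambda u(t,-\tau)f$ is itself a solution. We define
\[
\Omega(t)=\|(P-sv\hat z)\Phi(t)\|,\qquad s=\operatorname{sgn}t .
\]
Apply lemma 6.1 to $f$ and to $(T+V_1(-\tau))f$. This gives $\|\Phi\|\lesssim v^{-1}$ and $\|(h-v^2/2)\Phi\|\lesssim1$. By Hardy's inequality, $\|P\Phi\|\lesssim1$, and so $\Omega\lesssim1$.

We first show that $\nu(t)=\la\Phi,|V_1|\Phi\ra$ is small on average. Let $G=\frac12(P\cdot\nabla\la z\ra+\nabla\la z\ra\cdot P)$. The Hessian of $\la z\ra$ is at least $\la z\ra^{-3}$, and we keep only half of it. Then
\[
i[h,G]\ge\tfrac12P\cdot\la z\ra^{-3}P+\la z\ra^{-1}V_1-C\ge\re\,(\la z\ra^{-3}h)+|z|^2\la z\ra^{-3}V_1-C .
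\]
The term containing $V_1$ is bounded by $|Z|$. Since $|\la\Phi,G\Phi\ra|\lesssim v^{-1}$, integration gives $\int_{-\tau}^{2\tau}\|\la z\ra^{-3/2}\Phi\|^2dt\lesssim v^{-3}$. Moreover $\nu\le|Z|(\|\Phi\|^2+2\|1_{|z|\le1}\Phi\|\|P\Phi\|)$. Hence
\[
\frac1\tau\int_{-\tau}^{2\tau}\nu\,dt\lesssim L^{-1/2}.
\]
We also have $\nu(-\tau)\lesssim v^{-1}$, because $\Phi(-\tau)$ is supported in $|z|\ge L/2$.

Next put $\xi=z/t$ and $X(t)=\|(P-\xi)\Phi\|$. By \eqref{orth} and lemma 6.1,
\[
X(-\tau)\lesssim\tau^{-1}\|\Lambda(x-b+\tau p)f\|\lesssim b_0/L .
\]
The pseudo-conformal identity reads $\frac d{dt}\big(\frac12t^2X^2+t^2\la\Phi,V_1\Phi\ra\big)=t\la\Phi,V_1\Phi\ra$. It gives
\[
t^2X^2\lesssim\tau^2\big(L^{-1/2}+\nu(t)\big).
\]

We have $\Omega\le X+\|(|\xi|-v)\Phi\|$. Let $a=(|\xi|-v)/(|\xi|+v)$. For $v|t|\ge1$ both $a$ and $\nabla_za$ are bounded. Therefore
\begin{align*}
\|(|\xi|-v)\Phi\|^2&=\re\la(\xi+P)a\Phi,(\xi-P)\Phi\ra+2\re\la a\Phi,(h-\tfrac12v^2-V_1)\Phi\ra\\
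&\lesssim X+X^2+\nu+v^{-1}.
\end{align*}
We use this for $|t|\ge\tau L^{-1/8}$, and $\Omega\lesssim1$ for the other times. We conclude that
\begin{equation}\label{Om}
\Omega(-\tau)^2+\frac1\tau\int_{-\tau}^{2\tau}\Omega^2dt\lesssim L^{-1/8}=b_0^{-6}.
\end{equation}

Now write $Z\hat z=s\eta(P-Y)$, where $Y=P-sv\hat z$. The conserved operator \eqref{RL} becomes
\[
\Big(1\mp\frac{is\eta}n\Big)P^\pm\Pi_l\pm\frac{is\eta}nY^\pm\Pi_l .
\]
We equate its values at $t$ and at $-\tau$, and solve for $(P^\pm\Pi_l)_t$. By \eqref{orth},
\[
\|(p_t-p-1_{t>0}\,\Xi)f\|\lesssim|\eta|\,(\Omega(t)+\Omega(-\tau)).
\]
This proves \eqref{ka}. The operator in \eqref{kb} equals $\int_{-\tau}^0(p_{t'}-p)\,dt'+\int_0^t(p_{t'}-p_t)\,dt'$, so \eqref{kb} follows from \eqref{Om}.

Hardy's inequality on each partial wave gives $\||z|^{-1}\Lambda^{-1}\Phi'\|\le\|P\Phi'\|$ for every $\Phi'\in H^1$. The choice $\Phi'=e^{-iv|z|}\Phi$ gives \eqref{kc}.\fine

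\section{The close collisions}

In this section $|b|\le b_0$, all times lie in $[-\tau,2\tau]$, and the scalar term of $V$ is dropped. The propagator $U_P$ of $p^2/2+V$ is the tensor product of $N$ copies of $u$. An index $j$ indicates that an operator of section 6 acts on $x_j$. We put $U_0(t)=e^{-itp^2/2}$.

Let $\vartheta$ be a smooth function of $|x|/L$, equal to $0$ for $|x|\le L/24$ and to $1$ for $|x|\ge L/12$. Define
\[
\|f\|_*=\|f\|_1+v\|\vartheta f\| .
\]
By \eqref{dX}, $d(f)\lesssim\|f\|_*\lesssim\tn f$ for $t_0\ge\tau$. If $e$ solves a Schr\"odinger equation with a real potential and a source $S$, then $\frac d{dt}\|\vartheta e\|\le CL^{-1}\|e\|_1+\|\vartheta S\|$. Hence
\begin{equation}\label{wt}
v\|\vartheta e(t)\|\lesssim v\|\vartheta e(s)\|+\sup\|e\|_1+L\sup\|\vartheta S\| .
\end{equation}
With lemma 6.1 this gives $\|U_Pf\|_*\lesssim\|f\|_*$. We need a similar bound for the full dynamics.

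\hd{Lemma 7.1.} {\em There is $C_1$, independent of $\delta$, such that the following holds for $t\ge s$.

{\rm(i)} If $i\partial_te=He+S$ and $e(s)=0$, then
\[
\tn{e(t)}\lesssim L^{C_1}\Big(v^{-1}\sup\|S\|+\int\big(v\|S\|+\|\partial_tS\|_{-1}\big)dt\Big).
\]

{\rm(ii)} If $i\partial_te=He+VG$ and $e(s)=f$, then}
\[
\|e(t)\|_*\lesssim L^{C_1}\Big(\|f\|_*+|\eta|\sup\big(\|G\|_2+v^{-1}\|\partial_tG\|_1+v\|\vartheta G\|_1\big)\Big).
\]

\hd{Proof.} (i) Let $\mathcal R=(H(t)+C_0v^2)^{-1}$ with $C_0$ large. Then $\tn{\mathcal Rf}\lesssim\min\{\|f\|_{-1},\|f\|/v\}$. The function $e+\mathcal RS$ solves the equation with the source
\[
C_0v^2\mathcal RS+i\mathcal R\,\partial_tS-i\mathcal R(\partial_tV)\mathcal RS .
\]
The norm $\tn\cdot$ of this source is $O(v\|S\|+\|\partial_tS\|_{-1})$. So lemma 4.1 applies.

(ii) Put $\mathcal N=\|f\|_1+|\eta|\sup(\|G\|_2+v^{-1}\|\partial_tG\|_1)$. By \eqref{wt} it suffices to show that $\|e\|_1\lesssim L^C\mathcal N$. We split $f$ and $G$ at $|p|=v$. For the high frequency parts we have $\tn f\lesssim\mathcal N$ and $v\|VG\|+\|\partial_t(VG)\|_{-1}\lesssim v\mathcal N$. So lemma 4.1 and (i) apply.

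For the low frequency parts let $y=y[f,G]$ solve $i\partial_ty=(p^2/2+V)y+VG$ with $y(s)=f$. Then $\|y\|\lesssim\|f\|+|\eta|L\sup\|G\|_1$. We also have
\[
y(t)=-G(t)+U_P(t,s)(f+G(s))-i\int_s^tU_P(t,t')\big(i\partial_{t'}-\tfrac12p^2\big)G(t')\,dt' .
\]
So $py-y[pf,pG]$ consists of commutators, which lemma 6.1 estimates. We obtain
\begin{equation}\label{y1}
\|y\|_1\lesssim\|f\|_1+|\eta|L\sup\big(\|G\|_2+v^{-1}\|G\|_3+v^{-1}\|\partial_tG\|_1\big).
\end{equation}
For frequencies below $v$ the right side is $O(L\mathcal N)$.

The derivative $\mathcal D=\partial_t+v\sum_j\partial_{j,3}$ commutes with $V$. Thus $\mathcal Dy$ solves the same equation with $\mathcal DG$ in place of $G$. Its initial value is given by
\begin{equation}\label{Dy}
i\mathcal Dy=\sum_j\big(T_jy+V_j(y+G)\big).
\end{equation}
It follows that $\|\mathcal Dy\|\lesssim vL\mathcal N$, and hence $\|\partial_ty\|\lesssim vL\mathcal N$. The difference $e-y$ has the source $Wy$, and $v\|Wy\|+\|W\partial_ty\|_{-1}\lesssim vL\mathcal N$. We conclude by (i).\fine

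For $0<r<1$ we write $W=W^s+W^r$. Here $W^s$ is the sum of the Coulomb terms, each smoothly cut off between the distances $r$ and $2r$. Let $\varpi$ be the sum of $|y|^{-1}1_{|y|\le2r}$ over $y=x_j-a_k$ and $y=x_i-x_j$. By Hardy's inequality,
\begin{equation}\label{split}
\|W^sf\|+\|(\nabla W^s)f\|_{-1}\le C\|\varpi f\|,\qquad\|W^sf\|_{-1}\le Cr\|f\|_1 .
\end{equation}
Also, $W^r$ has norm at most $C/r$ for $\|\cdot\|_1$ and for $\|\cdot\|_*$. By Sobolev's inequality, $\|\varpi\varphi\|\le Cr^{1/2}$. The choice $r=k^{-2/3}$ then gives $\|1_{|p|\ge k}W\varphi\|\le Ck^{-1/3}$. Since $p^2\varphi=-2W\varphi$, we have $\varphi\in H^{9/4}$.

Let $C_2=4C_1+4$. We define $F$ by cutting $\varphi$ off smoothly inside $|x|\le b_0/2$ and convolving with a radial mollifier of width $L^{-C_2}$. Then $F$ does not depend on $b$, it is supported in $|x|\le b_0$, and
\begin{equation}\label{F}
\|F-\varphi\|_2\lesssim L^{-C_1-1},\qquad\|\la x\ra^2F\|_2\lesssim1,\qquad\|F\|_{2+k}\lesssim L^{C_2k}.
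\end{equation}
We fix $\delta$ so small that $L^Cv^{-1/12}\le L^{-1}$ for $C=C_2$ and for the finitely many exponents $C$ that occur below. Put
\[
F_t=U_0(t+\tau)F,\qquad g(t)=U_P(t,-\tau)F-F_t .
\]

\hd{Proposition 7.2.} {\em Up to a phase of $\psi_b$, one has $\|\psi_b(t)-\varphi-g(t)\|_*\lesssim|\eta|/L$. Moreover, for $i\ne j$,}
\begin{equation}\label{greg}
\|p_ip_jg\|+v^{-1}\|T_jg+V_j(g+F_t)\|_1\lesssim|\eta|L^C .
\end{equation}
Here $p_ip_j$ stands for any product of a component of $p_i$ and a component of $p_j$.

\hd{Proof.} Apply proposition 5.1 with $t_1=-\tau$, and mollify the resulting function at the scale $L^{-C_2}$. We obtain a smooth $f$, supported in $|x|\le L/24$, with
\[
\|f\|_{2+k}\lesssim|\eta|L^{C_2k-1},\qquad\|\psi_b(-\tau)-\varphi-f\|_*\lesssim|\eta|L^{-C_1-1}.
\]
Put $y=U_P(t,-\tau)f+g(t)$. Since $\|U_Pf\|_*\lesssim|\eta|/L$, it suffices to estimate $e=\psi_b-\varphi-y$. It solves
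\begin{equation}\label{eq}
i\partial_te=He+V(\varphi-F_t)+W^ry+W^sy ,
\end{equation}
where we take $r=v^{-1/2}$. Taylor's formula in $t$ and the support of $F$ give $\|F_t-F\|_2\lesssim\tau L^C$ and $\|\vartheta F_t\|_1\lesssim\tau^2L^C$. So by lemma 7.1(ii), the initial value and the first source contribute $O(|\eta|/L)$ to $\|e\|_*$.

We need some regularity of $y$. With $y_j=T_jy+V_j(y+F_t)$, we claim that
\begin{equation}\label{yreg}
\|y\|_*+\|p_ip_jy\|+v^{-1}\|y_j\|_1+v^{-1}\|p_j^2y\|\lesssim|\eta|L^C\qquad(i\ne j).
\end{equation}
The first term is bounded by \eqref{y1} and \eqref{wt}, since $y=y[f,F_t]$. For the second, lemma 6.1 and the product form of $U_P$ show that $[p_ip_j,U_P]$ has norm $O(|\eta|)$ from $H^2$ to $L^2$. For the third, the conservation of $T_j+V_j$ gives
\[
y_j=y\big[\,T_jf+V_j(-\tau)(f+F),\ T_jF_t\,\big].
\]
Here $V_j(-\tau)$ is smooth on the support of $f+F$, so \eqref{y1} applies. The fourth bound follows from the first and the third. The same argument with $f=0$ proves \eqref{greg}.

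By Duhamel's formula and lemma 7.1(ii), the source $W^ry$ contributes $O(|\eta|L^C\tau/r)=O(|\eta|/L)$. For the source $W^sy$ we show that
\begin{equation}\label{sing}
\frac1\tau\int\|\varpi y\|\,dt\lesssim|\eta|L^Cv^{-1/12}.
\end{equation}
Consider a term of $\varpi$ containing $x_i-x_j$. The integral $\int_{\R^3}\la k\ra^{-2}\la k'-k\ra^{-2}dk$ is bounded in $k'$. Hence the $L^2$ norm of $y$ on each plane $x_i-x_j={\rm const}$ is at most $C\|\la p_i\ra\la p_j\ra y\|$. So this term contributes $O(|\eta|L^Cr^{1/2})$.

Consider a term containing $x_j-a_k$, and let $\rho=v^{-1/12}$. The times at which $|R(t)-a_k|\le3\rho$ form a fraction $O(\rho)$ of the interval. There we use Hardy's inequality. At the other times let $\zeta(x_j)$ be a cutoff which is $1$ within distance $\rho$ of $a_k$ and $0$ beyond $2\rho$. We have
\[
T_j\zeta y=\zeta y_j-\zeta V_j(y+F_t)+[T_j,\zeta]y .
\]
By \eqref{yreg} this gives $\|\la p_j\ra\la T_j/v\ra\zeta y\|\lesssim|\eta|L^C\rho^{-2}$. Now $2|T(k)|/v$ is at least the distance from $k$ to the sphere $|k-ve_3|=v$. So $\int\la k\ra^{-2}\la T(k)/v\ra^{-2}dk\le C\ln v$. By the Schwarz inequality, the norm of $\zeta y$ in the other variables is $O(|\eta|L^C\rho^{-2})$, uniformly in $x_j$. Since $r^{1/2}\rho^{-2}=v^{-1/12}$, this proves \eqref{sing}.

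By \eqref{Dy}, $i\mathcal Dy=\sum_jy_j$. Write $\partial_t=\mathcal D-v\sum_j\partial_{j,3}$ and use \eqref{split}. We get
\[
\|W^s\partial_ty\|_{-1}\lesssim r\|\mathcal Dy\|_1+v\|\varpi y\| .
\]
So lemma 7.1(i) bounds the contribution of $W^sy$ in \eqref{eq} by $O(|\eta|L^Cv^{-1/12})$.\fine

\hd{Proposition 7.3.} {\em For $|b|\le b_0$, up to errors $O(\eta^2b_0^{-3})$,}
\[
\mathcal E_b^\pm=\frac12\sum_j\|\Xi_jF\|^2,\qquad \mathcal P_b=\Big\|Q\prod_j|x_j^\perp-b|^{-2i\eta}\varphi\Big\|^2 .
\]

\hd{Proof.} By \eqref{F}, the functions $F^\alpha=b_0^{-|\alpha|}(x+\tau p)^\alpha F$ with $|\alpha|\le1/\delta+1$ are admissible in each variable $x_j$. They are finite in number. So we can choose $t_0\in[\tau,2\tau]$ at which all the corresponding functions $\Omega$ are $O(b_0^{-3})$. We write $g=g(t_0)$, $U_P=U_P(t_0,-\tau)$ and $U_0=U_0(t_0+\tau)$. We shall prove that
\begin{gather}
\|g\|_1\lesssim|\eta|,\qquad q(g)=\tfrac12\sum_j\|\Xi_jF\|^2+O(\eta^2b_0^{-3}),\label{c1}\\
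\|Qg\|=\Big\|Q\prod_j|x_j^\perp-b|^{-2i\eta}\varphi\Big\|+O(|\eta|b_0^{-3}),\label{c2}\\
d(g)\lesssim|\eta|b_0^{-3}.\label{c3}
\end{gather}
The statement then follows from propositions 7.2 and 4.3.

\emph{Proof of \eqref{c1}.} In $L^2$ the collision is described by a phase. Let $\epsilon=v^{-1/4}$, and let $V^\epsilon$ be $V$ with each distance $|z|$ replaced by $(|z|^2+\epsilon^2)^{1/2}$. The function $\chi=-\int_{-\tau}^tV^\epsilon ds$ satisfies
\[
|\chi|\lesssim|\eta|,\qquad|\nabla\chi|\lesssim|\eta|\sum_j(|x_j^\perp-b|+\epsilon)^{-1},\qquad|\Delta\chi|\lesssim|\eta|\epsilon^{-2}.
\]
By Sobolev's inequality, $\|(\nabla\chi)G\|\lesssim|\eta|\|G\|_2$ and $\|(V-V^\epsilon)G\|\lesssim|Z|\epsilon^{1/2}\|G\|_2$. Apply Duhamel's formula to $e^{i\chi}U_0(t+\tau)G$. With $m=e^{i\chi}-1$, taken at $t=t_0$, we get
\begin{equation}\label{eik}
\|(U_P-U_0)G-mG\|\lesssim|\eta|Lv^{-1/8}\|G\|_2 .
\end{equation}
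Write $pg=k+g'$, where $k=[p,U_P]F$ and $g'=(U_P-U_0)pF$. Lemma 6.1 and \eqref{eik} give $\|g\|_1\lesssim|\eta|$. Now compare the two identities
\begin{align*}
q(g)-\tfrac12\|k\|^2&=\re\la pg,g'\ra-\tfrac12\|g'\|^2+\la g,Wg\ra,\\
q(mF)-\tfrac12\|(\nabla m)F\|^2&=\re\la p\,mF,m\,pF\ra-\tfrac12\|m\,pF\|^2+\la mF,WmF\ra .
\end{align*}
The first terms on the right differ by the real part of
\[
\la pg,g'-m\,pF\ra+\la g-mF,\,p\cdot(m\,pF)\ra .
\]
So by \eqref{eik} and Hardy's inequality, the two right sides differ by $O(\eta^2L^Cv^{-1/8})$.

On the other hand $\im(\bar m\nabla m)=\nabla(\chi-\sin\chi)$. An integration by parts gives
\[
q(mF)-\tfrac12\|(\nabla m)F\|^2=\re\la|m|^2F,KF\ra+2\im\la(\chi-\sin\chi)F,KF\ra .
\]
This is $O(\eta^2/L)$, because $\|KF\|\lesssim\|F-\varphi\|_2$. Thus $q(g)=\frac12\|k\|^2+O(\eta^2/L)$. Since $\|k\|^2=\sum_j\|((p_j)_{t_0}-p_j)F\|^2$, formula \eqref{c1} follows from \eqref{ka}.

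\emph{Proof of \eqref{c2}.} By \eqref{eik} and \eqref{F}, $Qg$ differs from $Qm\varphi=Qe^{i\chi}\varphi$ by $O(|\eta|/L)$. For $|x|\le b_0$ an elementary integration gives
\[
\chi={\rm const}-\eta\sum_j\ln(|x_j^\perp-b|^2+\epsilon^2)+O(|\eta|b_0/L).
\]
We have $\ln(1+\epsilon^2/\rho^2)\le C(\epsilon/\rho)^{1/2}$ and $\||x_j^\perp-b|^{-1/2}\varphi\|\le C$. So removing $\epsilon$ costs $O(|\eta|\epsilon^{1/2})$. The region $|x|>b_0$ is negligible by the exponential decay of $\varphi$.

\emph{Proof of \eqref{c3}.} Choose smooth functions $\theta_w\ge0$ of $p/v$, supported in $|p-w|\le\kappa_w/4$. We require that their sum be $1$ on the union of the balls $|p-w|\le\kappa_w/8$. By the definition of the channels, a momentum $p$ outside this union falls under one of two cases.

In the first case $|p_j-ve_3|\notin[v/2,2v]$ for some $j$. We take such a $j$ with $|p_j|$ maximal. Then $|p_j|\ge v/2$ and $|p|+v\le C|T(p_j)|/v$. By \eqref{greg} and \eqref{kc}, these momenta contribute to $\tn g$ at most
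\[
C\sum_j\big(v^{-2}\|T_jg+V_jU_PF\|_1+v^{-1}\|V_jU_PF\|\big)\lesssim|\eta|b_0^{-3}.
\]
In the second case all $|p_j|\le3v$, and at least two of them exceed $cv$. Then $|p|+v\le C|p_i||p_j|/v$ for some $i\ne j$. By \eqref{greg} these momenta contribute $O(|\eta|L^C/v)$. Hence
\begin{equation}\label{mom}
\tn{g-\textstyle\sum_w\theta_wg}\lesssim|\eta|b_0^{-3}.
\end{equation}

Next we locate $g$ in space. Put $\mathcal T=U_0(-t_0)(U_P-U_0)$, so that $g=U_0(t_0)\mathcal TF$. By \eqref{kb},
\[
\|x\,\mathcal TF^\alpha-\mathcal T(x+\tau p)F^\alpha\|\lesssim\tau|\eta|b_0^{-3}.
\]
So the numbers $n_j=\max_{|\alpha|=j}v\|1_{|x|\ge\kappa_*\tau}\mathcal TF^\alpha\|$ satisfy $n_j\lesssim|\eta|b_0^{-3}+(b_0/L)n_{j+1}$ and $n_j\lesssim v$. After $\lceil1/\delta\rceil$ steps we obtain $n_0\lesssim|\eta|b_0^{-3}$.

Let $f_w$ be the restriction of $\theta_wg$ to $|x-wt_0|\le2\kappa_wt_0$. The operator
\[
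1_{|x-wt_0|>2\kappa_wt_0}\;\theta_w\,U_0(t_0)\;1_{|x|\le\kappa_*\tau}
\]
has norm smaller than any power of $1/v$. Indeed, the gradient in $p$ of the phase of its kernel has length at least $\frac38|x-wt_0|$, and $v^2t_0\ge v$. Therefore $v\|\theta_wg-f_w\|\lesssim|\eta|b_0^{-3}$. By \eqref{HS2} we also have $\tn{(1-\Gamma_w)\theta_wg}\lesssim|\eta|/v$. Together with \eqref{mom} and $\|f_w\|\lesssim|\eta|$, this proves \eqref{c3}.\fine

\hd{Proof of theorem 1.} In the appendix we show that
\begin{equation}\label{sum}
\frac12\int_{|b|\le b_0}\|\Xi_jF\|^2\,db=4\pi\eta^2\big[\ln(vb_0)+\gamma_E-B(\eta)\big]+O(\eta^2/b_0).
\end{equation}
We integrate proposition 7.3 over $|b|\le b_0$, use \eqref{sum} for each $j$, and add \eqref{far1}. The terms $\ln b_0$ and $\gamma_E$ cancel. We obtain $S^\pm=S_{BB}+O(\eta^2b_0^{-\delta/16})$, which is the claim for any $c<\delta^2/16$. By proposition 4.3 the same proof applies to $q(\psi_b(t))$.\fine

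\hd{Proof of theorem 2.} For large $|b|$ the function $|b|^{2iN\eta}\prod_j|x_j^\perp-b|^{-2i\eta}\varphi$ equals $(1+2i\eta\,b\cdot D/|b|^2)\varphi$, with an error at most $C|\eta||b|^{-2}$ in norm. So the integrand in the definition of $A(\eta)$ has angular mean $2\eta^2M|b|^{-2}$, up to $C\eta^2|b|^{-3}$. Hence the limit exists, and it is reached with an error at most $C/r$. We take $r=b_0$, use proposition 7.3, and add \eqref{far2}.\fine

\section{Appendix}

We prove \eqref{sum}, in the notation of section 6. The sum over angular momenta that appears is the one found by Lindhard and S\o rensen \cite{ls} for free electrons.

The vectors $P^+\Pi_lf$ and $P^-\Pi_lf$ carry the fractions $\frac{l+1}{2l+1}$ and $\frac l{2l+1}$ of $\|\Pi_l|P|f\|^2$. Put $s_n=n/(n^2+\eta^2)$. By \eqref{orth} and \eqref{Xi},
\begin{equation}\label{A1}
\frac12\|\Xi f\|^2=2\eta^2\sum_{l\ge0}\frac{s_l+s_{l+1}}{2l+1}\,\nu_l(b),\qquad\nu_l(b)=\|\Pi_l|P|f\|^2 .
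\end{equation}
We take for $f$ the function $F$ smoothly cut off to $|p|\le v/4$. We have $\|\Xi F\|\lesssim|\eta|$ and $\|\Xi(F-f)\|\lesssim|\eta|/v$. So this replacement changes the left side of \eqref{sum} by $O(\eta^2b_0^2/v)$.

At time $-\tau$ the angular momentum is $(x-b+\tau p)\times P$. Conjugation with $e^{-i\tau p^2/2}$ turns it into $(x-b)\times P$. On the support of $\hat f$ we use the coordinates $k=|P|$ and $p^\perp$. In these coordinates the solid angle is $dp^\perp/(k|P_3|)$. With $G=e^{-i\tau p^2/2}\hat f\,k/|P_3|$ we get
\[
\nu_l(b)=\sum_{|m|\le l}\int dk\,\Big|\int dp^\perp\,e^{ib\cdot p^\perp}\,\overline{Y_{lm}(P/k)}\,G(k,p^\perp)\Big|^2 .
\]
Plancherel's theorem and the identity $\sum_m|Y_{lm}|^2=(2l+1)/4\pi$ give
\begin{equation}\label{A2}
\int_{\R^2}\nu_l\,db=\pi(2l+1)\|G\|^2=\pi(2l+1)\big(1+O(L^{-1})\big).
\end{equation}

We show that $\nu_l$ is concentrated near $|b|=\lambda_l$, where $\lambda_l=\sqrt{l(l+1)}/v$. Let $\partial$ and $\Delta_\perp$ denote the derivatives in $p^\perp$ at fixed $k$. The Laplacian of the sphere of radius $k$ is
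\[
\Delta_\perp-k^{-2}\Big(\sum_{\alpha,\beta=1,2}p_\alpha p_\beta\,\partial_\alpha\partial_\beta+2p^\perp\cdot\partial\Big).
\]
We have $|k-v|\le|p|$, and $\sum_m|\partial^jY_{lm}|^2\le C(2l+1)\lambda_l^{2j}$ for $j\le2$. So for $\lambda_l\le v$,
\[
\sum_m\big|(\Delta_\perp+\lambda_l^2)(\overline{Y_{lm}}G)\big|^2\le C(2l+1)(1+\lambda_l)^2\big(|p||G|+|\partial G|+|\partial^2G|\big)^2 .
\]
By \eqref{F} the integral of the last factor is $O(1)$. Therefore
\[
\int_{\R^2}(|b|^2-\lambda_l^2)^2\,\nu_l\,db\lesssim(2l+1)(1+\lambda_l)^2 .
\]
Chebyshev's inequality and \eqref{A2} now give, for $\lambda_l\le v$,
\[
\frac1{\pi(2l+1)}\int_{|b|\le b_0}\nu_l\,db=1_{\lambda_l\le b_0}+O\big(L^{-1}+\la\lambda_l-b_0\ra^{-2}\big).
\]
We insert this in \eqref{A1}. Since $s_l+s_{l+1}\le C/(l+1)$, the error terms add up to $O(\eta^2/b_0)$. The terms with $\lambda_l>v$ contribute $O(\eta^2b_0^2v^{-2})$, because $\sum_l\nu_l(b)\le Cv^2$. The main term is
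\[
2\pi\eta^2\sum_{\lambda_l\le b_0}(s_l+s_{l+1})=4\pi\eta^2\sum_{1\le n\le vb_0}\Big(\frac1n-\frac{\eta^2}{n(n^2+\eta^2)}\Big)+O\Big(\frac{\eta^2}{vb_0}\Big).
\]
The last sum equals $\ln(vb_0)+\gamma_E-B(\eta)+O(1/vb_0)$. This proves \eqref{sum}.

\begin{thebibliography}{99}

\bibitem{bbff} M. Ballesteros, T. Benoist, M. Fraas, J. Fr\"ohlich, The appearance of particle tracks in detectors, Commun. Math. Phys. 385 (2021).

\bibitem{bff} T. Benoist, M. Fraas, J. Fr\"ohlich, The appearance of particle tracks in detectors II: the semi-classical realm, arXiv:2202.09558.

\bibitem{be} H. Bethe, Zur Theorie des Durchgangs schneller Korpuskularstrahlen durch Materie, Ann. Phys. 5 (1930), 325.

\bibitem{bl} F. Bloch, Zur Bremsung rasch bewegter Teilchen beim Durchgang durch Materie, Ann. Phys. 16 (1933), 285.

\bibitem{bo} N. Bohr, On the theory of the decrease of velocity of moving electrified particles on passing through matter, Phil. Mag. 25 (1913), 10.

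\bibitem{bon} M. V. Bondarenco, Nuclear and electronic contributions to Coulomb correction for Moli\`ere screening angle, arXiv:2107.11409.

\bibitem{ct} J. M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys. 34 (1973), 251.

\bibitem{dft} G. Dell'Antonio, R. Figari, A. Teta, A time-dependent perturbative analysis for a quantum particle in a cloud chamber, Ann. Henri Poincar\'e 11 (2010); arXiv:0907.5503.

\bibitem{dg} J. Derezi\'nski, C. G\'erard, Scattering Theory of Classical and Quantum $N$-Particle Systems, Springer, 1997.

\bibitem{es} V. Enss, B. Simon, Finite total cross-sections in nonrelativistic quantum mechanics, Commun. Math. Phys. 76 (1980), 177.

\bibitem{ew} V. Enss, R. Weder, The geometrical approach to multidimensional inverse scattering, J. Math. Phys. 36 (1995), 3902.

\bibitem{fr} V. Franco, Diffraction theory of scattering by hydrogen atoms, Phys. Rev. Lett. 20 (1968), 709.

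\bibitem{gr} G. M. Graf, Phase space analysis of the charge transfer model, Helv. Phys. Acta 63 (1990), 107.

\bibitem{in} M. Inokuti, Inelastic collisions of fast charged particles with atoms and molecules: the Bethe theory revisited, Rev. Mod. Phys. 43 (1971), 297.

\bibitem{it} H. T. Ito, High-energy behavior of total scattering cross sections for 3-body quantum systems, Publ. RIMS 29 (1993), 803.

\bibitem{jkw} T. Jecko, M. Klein, X. P. Wang, Existence and Born--Oppenheimer asymptotics of the total scattering cross-section in ion-atom collisions, in: Long Time Behaviour of Classical and Quantum Systems (Bologna, 1999), World Scientific, 2001.

\bibitem{kh} V. A. Khodyrev, On the origin of the Bloch correction in stopping, J. Phys. B 33 (2000), 5045.

\bibitem{ls} J. Lindhard, A. H. S\o rensen, Relativistic theory of stopping for heavy ions, Phys. Rev. A 53 (1996), 2443.

\bibitem{mm} V. I. Matveev, D. N. Makarov, The Bloch correction in the theory of energy losses of fast charged particles (in Russian), Zh. Tekh. Fiz. 82 (2012), no. 11.

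\bibitem{m} N. F. Mott, The wave mechanics of $\alpha$-ray tracks, Proc. R. Soc. London A 126 (1929), 79.

\bibitem{pa} W. Pauli, \"Uber das Wasserstoffspektrum vom Standpunkt der neuen Quantenmechanik, Z. Phys. 36 (1926), 336.

\bibitem{rt} C. Recchia, A. Teta, Semiclassical wave-packets emerging from interaction with an environment, arXiv:1305.0784.

\bibitem{ss} P. Sigmund, A. Schinner, The Bloch correction, key to heavy-ion stopping, J. Appl. Phys. 128 (2020), 100903.

\bibitem{wa} X. P. Wang, Total cross sections in $N$-body problems: finiteness and high energy asymptotics, Commun. Math. Phys. 156 (1993), 333.

\bibitem{wu} U. W\"uller, Geometric methods in scattering theory of the charge transfer model, Duke Math. J. 62 (1991), 273.

\bibitem{y} K. Yajima, Existence and regularity of propagators for multi-particle Schr\"odinger equations in external fields, Commun. Math. Phys. 347 (2016); arXiv:1508.05724.

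\bibitem{zh} G. M. Zhislin, A study of the spectrum of the Schr\"odinger operator for a system of several particles (in Russian), Trudy Moskov. Mat. Ob\v s\v c. 9 (1960), 81.

\end{thebibliography}

\end{document}
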